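\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\numberwithin{equation}{section}

\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\xv}{\mathbf{x}}
\newcommand{\ev}{\mathbf{e}}
\newcommand{\fv}{\mathbf{f}}
\newcommand{\gv}{\mathbf{g}}
\newcommand{\tv}{\mathbf{t}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\ord}{\operatorname{ord}}

\title[$S$-parts, square-free factors and the $abc$ problem]
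{$S$-parts and square-free factors of values of decomposable forms, and the $abc$ problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}\label{sec1}

Throughout, $S=\{p_1,\ldots,p_s\}$ denotes a finite, non-empty set of primes.
The $S$-part $[a]_S$ of a non-zero integer $a$ is its largest positive divisor
composed of primes from $S$. We write $Q(a)$ for the greatest square-free factor
of $a$, and $\log_i$ for the $i$-fold iterated logarithm. Our starting point is
the following theorem of Bugeaud, Evertse and Gy\H{o}ry \cite[Thm.~2.5]{BEG},
which extends work of Gross and Vincent \cite{GV} on polynomials in one variable.

\begin{thmalpha}\label{A}
Let $F\in\Zz[X,Y]$ be a binary form with at least three pairwise non-proportional
linear factors, whose splitting field has degree $d$, and put $P:=\max_i p_i$.
For all coprime integers $x,y$ with $F(x,y)\neq0$ one has
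\[
[F(x,y)]_S\le C|F(x,y)|^{1-\kappa},\qquad
\kappa^{-1}=c^s\,P^d\,(\log p_1\cdots\log p_s)^d,
\]
where $c$ and $C$ are effectively computable in terms of $F$.
\end{thmalpha}

The same estimate is proved in \cite{BEG} for a large class of decomposable forms.
The factor $P^d$ is inherited from the theory of linear forms in $p$-adic logarithms.
For polynomials in one variable it can be avoided, and this leads to a lower bound
for $\log Q(f(x))$ of order $\log_2|x|\log_3|x|/\log_4|x|$. The corresponding bound for
values of forms is left open at the end of \cite{BEG}.

The same factor is an obstacle in the $abc$ problem. Let $a,b,c$ be coprime positive
integers with $a+b=c$, and put $R:=Q(abc)$. Stewart and Tijdeman \cite{ST} bounded
$\log c$ by a power of $R$, and Stewart and Yu \cite{SY} obtained
$\log c\ll R^{1/3}(\log R)^3$. If $a\le c^{1-\eta}$ with $\eta>0$ fixed, then complex
logarithms suffice, and Pasten \cite{Pa2} combined them with his work on Shimura
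curves \cite{Pa1} to show that
\begin{equation}\label{1.1}
\log_2c\ll\sqrt{\log R\cdot\log_2R}.
\end{equation}
For arbitrary triples, Zhang \cite{Zh} has recently proposed a proof of
$\log_2c=o(\log R)$. Building on this, Pasten \cite{Pa3} established the following.

\begin{thmalpha}\label{B}
For all coprime positive integers $a,b,c$ with $a+b=c$ and $R$ large, one has
$\log_2c\ll\log R/\log_2R$.
\end{thmalpha}

We prove that \eqref{1.1} holds for all triples. We deduce this from a new form of
Theorem \ref{A}, in which both $c^s$ and $P^d$ are replaced by a power of
\[
L(R):=\exp\sqrt{\log R\cdot\log_2R},
\]
taken at $R=p_1\cdots p_s$. (For $1\le R<16$ we put $L(R):=L(16)$.) We obtain the same
estimate for the decomposable forms considered in \cite{BEG}, and thereby settle the
question mentioned above. All this follows from a height bound for unit equations
over arbitrary number fields.

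We make no use of estimates for linear forms in logarithms. The proof consists of a
lower bound for a twisted height on $K^m$, and a box principle which produces a vector
violating this bound. The box principle is an adaptation of the one in
\cite[\S5]{Pa3}, which is based on \cite{Zh}; the idea of rounding a multiple of the
vector of exponents goes back to Bombieri \cite{Bo}. The shape of our space of
auxiliary polynomials is also taken from \cite{Pa3}. What is new is the lower bound,
Proposition \ref{prop3.1}. Its counterpart \cite[Lemma 3.1]{Pa3} has an error term of
order $m2^m$, which restricts $m$ to be about $\log_2R$. Our error term is of order
$m\log m$, and we can take $m$ close to $\sqrt{\log R}$. To achieve this we use an
interpolation determinant, in the sense of Laurent \cite{La}, in which the conditions
at two points together balance the number of monomials. Its non-vanishing follows
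from the semistability of symmetric powers of a vector bundle. The use of semistability
in Diophantine approximation is due to Faltings and W\"ustholz \cite{FW}.

The results are stated in Section \ref{sec2}. The two steps just described are carried
out in Sections \ref{sec3} and \ref{sec4}. Section \ref{sec5} deals with $S$-parts,
Section \ref{sec6} with square-free factors and the $abc$ problem, and Section
\ref{sec7} contains some comments.

\section{Results}\label{sec2}

\subsection{Results for binary forms}

Subscripts to the symbols $\ll$, $\gg$ and $O$ indicate on which parameters the implied
constants depend. We begin with the new form of Theorem \ref{A}.

\begin{thm}\label{thm2.1}
Let $F\in\Zz[X,Y]$ be a binary form with at least three pairwise non-proportional
linear factors, whose splitting field has degree $d$. For all coprime integers $x,y$
with $F(x,y)\neq0$ we have
\[
[F(x,y)]_S\le3|F(x,y)|^{1-\kappa},\qquad
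\kappa^{-1}=L(p_1\cdots p_s)^{c_1}(\log p_1\cdots\log p_s)^d,
\]
where $c_1$ is effectively computable in terms of $F$.
\end{thm}

The factor $L(p_1\cdots p_s)^{c_1}$ is $P^{o(1)}$ if $s$ is fixed and $P\to\infty$. It is
$\exp(O_F(\sqrt s\log s))$ if $S$ consists of the first $s\ge2$ primes. Applied to the
form $XY(X+Y)$ and combined with a theorem of Pasten, Theorem \ref{thm2.1} leads to the
following improvement of Theorem \ref{B}.

\begin{thm}\label{thm2.2}
There is an absolute constant $c_2$ such that for all coprime positive integers $a,b,c$
with $a+b=c$ we have
\[
\log c\le L(R)^{c_2},\qquad\mbox{where }R=Q(abc).
\]
\end{thm}

Thus $\log c\le\exp\big(c_2\sqrt{\log R\cdot\log_2R}\,\big)$ whenever $R\ge16$.
More generally, we have the following.

\begin{thm}\label{thm2.3}
Let $F\in\Zz[X,Y]$ be a binary form which is divisible in $\Zz[X,Y]$ by a cubic form of
non-zero discriminant. Let $x,y$ be coprime integers with $F(x,y)\neq0$, and put
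$H:=\max(|x|,|y|)$. If $H$ is sufficiently large in terms of $F$, then
\[
\log Q(F(x,y))\gg_F\frac{(\log_2H)^2}{\log_3H}.
\]
\end{thm}

\subsection{Results for decomposable forms}

We recall the setting of \cite[\S2.3]{BEG}. Let $q\ge2$, and let
$F\in\Zz[X_1,\ldots,X_q]$ be a non-zero form which factors into linear forms over its
splitting field $K$. Put $d:=[K:\Qq]$, and let $\LL_F$ be a maximal set of pairwise
non-proportional linear factors of $F$ over $K$. Two distinct forms $\ell,\ell'\in\LL_F$
are called \emph{adjacent} if $\alpha\ell+\alpha'\ell'+\alpha''\ell''=0$ for some
$\ell''\in\LL_F$ and $\alpha,\alpha',\alpha''\in K^*$. Let $\LL_1,\ldots,\LL_k$ be the
connected components of the resulting graph. We assume that
\begin{equation}\label{2.1}
\begin{array}{l}
\LL_F\mbox{ has rank }q,\mbox{ and if }k>1,\mbox{ then }X_q\mbox{ lies in}\\
\mbox{the $K$-linear span of each of }\LL_1,\ldots,\LL_k.
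\end{array}
\end{equation}
As explained in \cite{BEG}, this covers discriminant forms, index forms and certain norm
forms. We call $\xv\in\Zz^q$ \emph{admissible} if its coordinates have greatest common
divisor $1$, $F(\xv)\neq0$, and $x_q\neq0$ in case $k>1$. We denote by $\|\xv\|$ the
maximum norm.

\begin{thm}\label{thm2.4}
Assume \eqref{2.1}. There is a number $c_3$, effectively computable in terms of $F$,
such that with
\[
\kappa^{-1}=L(p_1\cdots p_s)^{c_3}(\log p_1\cdots\log p_s)^d
\]
we have, for every admissible $\xv$,
\begin{gather}
\log\|\xv\|\le\kappa^{-1}\Big(1+\log\frac{|F(\xv)|}{[F(\xv)]_S}\Big),\label{2.2}\\
[F(\xv)]_S\le3|F(\xv)|^{1-\kappa}.\label{2.3}
\end{gather}
\end{thm}

A binary form with at least three pairwise non-proportional linear factors satisfies
\eqref{2.1} with $k=1$, so Theorem \ref{thm2.1} is a special case. The next corollary
answers the question raised in \cite[\S9]{BEG}.

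\begin{cor}\label{cor2.5}
Assume \eqref{2.1}, let $\epsilon>0$, and let $F_0=F(\xv)$ with $\xv$ admissible. Then
\[
\log Q(F_0)\ge\Big(\frac1d-\epsilon\Big)\frac{\log_2|F_0|\cdot\log_3|F_0|}{\log_4|F_0|},
\]
provided that $|F_0|$ exceeds an effectively computable number depending on $F$ and
$\epsilon$.
\end{cor}

\subsection{Results over number fields}

Let now $K$ be any number field, of degree $d$ and discriminant $D_K$. We denote by $h$
the absolute logarithmic height and by $N\fa$ the norm of a fractional ideal $\fa$.
Let $z\in K\setminus\{0,1\}$, and let $\PP,\QQ$ be finite, possibly empty, sets of prime
ideals of $K$. Put
\begin{gather*}
\Theta:=|D_K|^{1/2}\prod_{\fp\in\PP}\frac{\log N\fp}{1-1/N\fp},\qquad
W:=3+\frac1d\log\Big(\Theta\prod_{\fp\in\QQ}N\fp\Big),\\
M:=1+\frac1d\sum_{\fp\notin\PP}|\ord_\fp z|\log N\fp .
\end{gather*}

\begin{thm}\label{thm2.6}
Assume that
\begin{equation}\label{2.4}
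\frac1d\sum_{\fp\notin\QQ}\max\big(0,\ord_\fp(z-1)\big)\log N\fp\le\frac12h(z).
\end{equation}
Then
\[
h(z)\le M\,\Theta\,\exp\big(c_0\,d\sqrt{W\log W}\,\big),
\]
where $c_0$ is an effectively computable absolute constant.
\end{thm}

If $z$ and $1-z$ are units outside $\PP$, then we may take $\QQ=\PP$. In that case
\eqref{2.4} holds and $M=1$, so we obtain a bound for the solutions of the $S$-unit
equation. In contrast with the bounds of Gy\H{o}ry and Yu \cite{GY}, it contains neither
the largest of the norms $N\fp$ nor a factor $c^{\#\PP}$. Another consequence is the
following.

\begin{cor}\label{cor2.7}
Let $a>b\ge1$ be coprime integers. For all sufficiently large $n$ we have
$\log Q(a^n-b^n)\gg(\log n)^2/\log_2n$, with effectively computable constants depending on
$a$ and $b$.
\end{cor}

\section{A lower bound for twisted heights}\label{sec3}

Let $K$ be a number field of degree $d$. For a place $v$ of $K$ above $p\le\infty$, let
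$|\cdot|_v$ be the absolute value on $\overline{K_v}$ extending $|\cdot|_p$, and put
$d_v:=[K_v:\Qq_p]/d$. Then $\sum_vd_v\log|x|_v=0$ and $h(x)=\sum_vd_v\log^+|x|_v$ for
$x\in K^*$. We put $\varepsilon_v:=1$ if $v$ is infinite and $\varepsilon_v:=0$ if $v$ is
finite.

Fix $z\in K\setminus\{0,1\}$. Let $\Sigma$ consist of the finite places with
$|z-1|_v<1$ and the infinite places with $|z-1|_v\le1/8$. Put $\lambda_v:=-\log|z-1|_v$ for
$v\in\Sigma$, and $\lambda_v:=0$ otherwise. Since $h(1/(z-1))\ge h(z)-\log2$, we have
\begin{equation}\label{3.1}
\sum_vd_v\lambda_v\ge h(z)-\log16.
\end{equation}

Let $m\ge2$, and let $w>0$ and $t_1,\ldots,t_m$ be rational numbers with
\begin{equation}\label{3.2}
0\le t_1<\cdots<t_m\le\frac1{2m},\qquad t_{j+1}-t_j\ge2w\quad(1\le j<m).
\end{equation}
In particular $w\le1/8$. For $\xv=(x_1,\ldots,x_m)\in K^m$ we define
\[
\|\xv\|_v:=
\begin{cases}
\max_j|x_j|_v\,|z|_v^{-t_j}&\mbox{if }v\notin\Sigma,\\[0.1cm]
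\max_j\max\big(|z-1|_v^w\,|x_j|_v,\ |x_j-x_1|_v\big)&\mbox{if }v\in\Sigma,
\end{cases}
\]
and $H(\xv):=\prod_v\|\xv\|_v^{d_v}$.

\begin{prop}\label{prop3.1}
For every $\xv\in(K^*)^m$ we have
\[
\log H(\xv)\ge-\frac{4w\,h(z)}m-5m\log m.
\]
\end{prop}

We fix $\xv\in(K^*)^m$ and start with some preparations. Put
\[
\theta:=\frac wm,\qquad\eta:=\frac{w+\theta}m,\qquad\sigma:=1+\frac1m,\qquad
t^*:=t_1+\cdots+t_m\le\frac12 .
\]
Let $n$ be a positive integer such that $\eta n\in\Zz$. Let $\NN$ be the set of
$\mu\in\Zz_{\ge0}^m$ with $\mu_1+\cdots+\mu_m=n$, and put $N:=\#\NN$. Denote by $\VV$ the
$K$-vector space spanned by the monomials
\begin{equation}\label{3.3}
X^iY^\mu=X^iY_1^{\mu_1}\cdots Y_m^{\mu_m},\qquad
\mu\in\NN,\quad i\in\Zz,\quad0\le i+\tv\cdot\mu<\eta n,
\end{equation}
where $\tv=(t_1,\ldots,t_m)$. Each $\mu$ occurs exactly $\eta n$ times, so
$\dim\VV=\eta nN$. By \eqref{3.2}, these monomials satisfy $|i|\le n/m$.

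Given $P\in\VV$ and a basis $\gv=(\gv_1,\ldots,\gv_m)$ of $K^m$ or of $\overline{K_v}^m$,
define Laurent polynomials $P_{\gv,\nu}$ by
\[
P(X;y_1\gv_1+\cdots+y_m\gv_m)=\sum_{\nu\in\NN}P_{\gv,\nu}(X)\,y^\nu .
\]
For $\zeta\neq0$ and $\omega>0$, denote by $\Phi(\zeta,\omega,\gv)$ the family of linear
forms
\[
P\longmapsto\frac1{r!}P_{\gv,\nu}^{(r)}(\zeta),\qquad
\nu\in\NN,\quad r\in\Zz,\quad0\le r<\omega\nu_1.
\]
Let $\epsilon_1,\ldots,\epsilon_m$ be the standard basis of $K^m$. We use the two bases
\[
\ev:=\big((1,\ldots,1),\epsilon_2,\ldots,\epsilon_m\big),\qquad
\fv:=\big(\xv,x_1^{-1}\epsilon_2,\epsilon_3,\ldots,\epsilon_m\big),
\]
both of determinant $1$. We call $\Phi(1,w,\ev)$ the \emph{first family} and
$\Phi(z,\theta,\fv)$ the \emph{second family}.

\begin{lem}\label{lem3.2}
If $P\in\VV$ is annihilated by all the forms of both families, then $P=0$.
\end{lem}

\begin{proof}
Let $g$ be a common denominator of $t_1,\ldots,t_m,w,\theta,\eta$. Let $C$ be the smooth
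projective curve over $\overline K$ with function field
\[
\mathcal K:=\overline K\big(X^{1/g},(X-1)^{1/g},(X-z)^{1/g}\big).
\]
It is a Galois cover of the $X$-line, of degree $g'$ say. We define a vector bundle $\EE$ on
$C$, with generic fibre $\mathcal K^m$, by prescribing the following local bases:
\[
\begin{array}{ll}
X^{t_1}\epsilon_1,\ldots,X^{t_m}\epsilon_m&\mbox{at the points above }0,\\
X^{t_1-\eta}\epsilon_1,\ldots,X^{t_m-\eta}\epsilon_m&\mbox{at the points above }\infty,\\
(X-1)^{-w}\ev_1,\ev_2,\ldots,\ev_m&\mbox{at the points above }1,\\
(X-z)^{-\theta}\fv_1,\fv_2,\ldots,\fv_m&\mbox{at the points above }z,\\
\epsilon_1,\ldots,\epsilon_m&\mbox{at all other points.}
\end{array}
\]
Its degree is $g'\big(-t^*+(t^*-m\eta)+w+\theta\big)=0$.

We claim that $\EE$ is semistable. Suppose it is not, and let $\mathcal F$ be its maximal
destabilizing subbundle. It has positive degree, and rank $\rho$ with $0<\rho<m$. The
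Galois group of the cover acts coordinatewise on $\mathcal K^m$ and preserves $\EE$. By
uniqueness it preserves $\mathcal F$, so the generic fibre of $\mathcal F$ is spanned by a
subspace $U$ of $\overline K(X)^m$. Choose Pl\"ucker coordinates $u_J\in\overline K[X]$ of
$U$ without a common zero, where $J$ runs through the $\rho$-element subsets of
$\{1,\ldots,m\}$, and put $t_J:=\sum_{j\in J}t_j$. Computing the divisor of the rational
section $(u_J)$ of $\bigwedge^\rho\mathcal F$ in the above local bases, we find
\begin{equation}\label{3.4}
\frac{\deg\mathcal F}{g'}=\min_J(\ord_0u_J-t_J)+\min_J(t_J-\deg u_J)-\rho\eta+w'+\theta',
\end{equation}
where the minima are taken over the $J$ with $u_J\neq0$. Here $w'=w$ if the fibre of $U$ at
$X=1$ contains $\ev_1$, and $w'=0$ otherwise. Likewise, $\theta'=\theta$ if the fibre of $U$
at $X=z$ contains $\xv$, and $\theta'=0$ otherwise. We distinguish three cases.

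If some $u_J$ is non-constant, then the first minimum is at most $0$ and the second is at
most $t^*-1\le-1/2$. So \eqref{3.4} is negative.

If all $u_J$ are constant and $U$ is not a coordinate subspace, then there are two sets
$J,J'$ which differ by the exchange of one element and satisfy $u_Ju_{J'}\neq0$. By
\eqref{3.2} we have $|t_J-t_{J'}|\ge2w$. So \eqref{3.4} is at most
$-2w-\rho\eta+w+\theta<0$.

If $U$ is a coordinate subspace, then it contains neither $\ev_1$ nor $\xv$, because these
vectors have no zero coordinate. So \eqref{3.4} equals $-\rho\eta<0$.

This proves the claim. Since the characteristic is zero, it follows that
$\operatorname{Sym}^n(\EE^\vee)$ is semistable of degree $0$; see \cite[\S6.4]{Laz}.

Now view $P$ as a homogeneous polynomial function on $\mathcal K^m$. Its coefficients with
respect to the local basis above $0$ are linear combinations of the functions
$X^{i+\tv\cdot\mu}$, and so are regular there. Above $\infty$ they are linear combinations of
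the functions $X^{i+\tv\cdot\mu-\eta n}$, and so vanish there, by \eqref{3.3}. Above $1$ and
$z$ they are $(X-1)^{-w\nu_1}P_{\ev,\nu}$ and $(X-z)^{-\theta\nu_1}P_{\fv,\nu}$, which are
regular by assumption. They are clearly regular at the other points. Thus $P$ is a global
section of $\operatorname{Sym}^n(\EE^\vee)$ which has a zero. If $P\neq0$, it generates a line
subbundle of positive degree, contrary to semistability.
\end{proof}

Consider the matrix whose rows are the forms of the two families and whose columns are
indexed by the monomials \eqref{3.3}. By Lemma \ref{lem3.2}, its columns are linearly
independent. By symmetry $\sum_\nu\nu_1=nN/m$, so the number of rows is
\[
\sum_{\nu\in\NN}\big(\lceil w\nu_1\rceil+\lceil\theta\nu_1\rceil\big)\le\eta nN+2N.
\]
Hence we can append at most $2N$ \emph{extra columns}, each of them a standard unit vector,
so as to obtain an invertible square matrix. Let $\Delta\in K^*$ be its determinant.

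We shall estimate $|\Delta|_v$ as $n\to\infty$. Until the end of this section, the symbols
$O$, $o$ and $\sim$ refer to this limit, all other data, including $v$, being fixed. Put
\[
\Xi:=\frac{n^2N}{m(m+1)}.
\]
The second moments of the uniform distribution on a simplex give
\begin{equation}\label{3.5}
\sum_{\nu\in\NN}\nu_1^2\sim2\Xi,\qquad\sum_{\nu\in\NN}\nu_1\nu_2\sim\Xi.
\end{equation}
Consequently, summing over the pairs $(r,\nu)$ which index a family $\Phi(\zeta,\omega,\gv)$,
we have
\begin{equation}\label{3.6}
\sum_{(r,\nu)}\frac nm\sim\sigma\omega\,\Xi,\qquad\sum_{(r,\nu)}r\sim\omega^2\,\Xi.
\end{equation}

\begin{lem}\label{lem3.3}
Let $\gv,\gv'$ be bases of $\overline{K_v}^m$, independent of $n$, with $\det\gv=1$,
$\det\gv'=\tau$ and $\gv_1=\beta\gv_1'$. Then $\Phi(\zeta,\omega,\gv')$ is obtained from
$\Phi(\zeta,\omega,\gv)$ by a linear transformation whose entries have absolute values at
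most $e^{O(n)}$, and whose determinant $D$ satisfies
\[
\log|D|_v=\omega\,\Xi\log|\tau/\beta|_v+o(\Xi).
\]
\end{lem}

\begin{proof}
The coordinates with respect to the two bases are related by
\[
y_1=\beta^{-1}y_1'+\sum_{j\ge2}a_jy_j',\qquad(y_2,\ldots,y_m)=(y_2',\ldots,y_m')A,
\]
where $\det A=\beta\tau$. Hence $P_{\gv',\nu'}$ is a linear combination of the $P_{\gv,\nu}$
with $\nu_1\ge\nu_1'$, with coefficients of absolute values at most $e^{O(n)}$. So the
transformation exists and is block triangular. For each pair $(r,j)$ with $0\le r<\omega j$
it has a diagonal block, indexed by the $\nu$ with $\nu_1=j$, which is $\beta^{-j}$ times
the $(n-j)$-th symmetric power of $A$. By triangularizing $A$ and using symmetry, we see that
this block has determinant $\prod_{\nu_1=j}\beta^{-\nu_1}(\det A)^{\nu_2}$. Therefore
\[
D=\prod_{\nu\in\NN}\big(\beta^{-\nu_1}(\beta\tau)^{\nu_2}\big)^{\lceil\omega\nu_1\rceil},
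\]
and the lemma follows from \eqref{3.5}.
\end{proof}

\begin{lem}\label{lem3.4}
For every place $v$ we have $\log|\Delta|_v\le\theta\,\Xi A_v+o(\Xi)$, where
\begin{align*}
A_v:={}&\log\|\xv\|_v-(t^*+\theta)\log|z|_v+\sigma(w+\theta)\log^+|z|_v\\
&-(w-\theta)\lambda_v+4\varepsilon_v\,m\log m.
\end{align*}
\end{lem}

\begin{proof}
We write $|\cdot|$ for $|\cdot|_v$ and $\varepsilon$ for $\varepsilon_v$, and put
\[
\gamma:=2^\varepsilon,\qquad
c_\mu:=\Big(\frac{n!}{\mu_1!\cdots\mu_m!}\Big)^{\varepsilon/2}\quad(\mu\in\NN).
\]
An $m\times m$ matrix over $\overline{K_v}$ is called \emph{isometric} if it is unitary ($v$
infinite) or invertible over the valuation ring ($v$ finite). We use two facts.
\begin{itemize}
\item[(a)] If $Y=Uy$ with $U$ isometric, then the coefficient of $y^\nu$ in $Y^\mu$ has
absolute value at most $c_\nu/c_\mu$.
\item[(b)] If $i$ is an integer with $-n/m\le i\le n/m$, then
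$\big|\binom ir\big|\le\gamma^{n/m+r}$ for all $r\ge0$.
\end{itemize}
Both are clear for finite $v$. For infinite $v$, (a) holds because the hermitian norm for
which the $c_\mu Y^\mu$ form an orthonormal basis is invariant under unitary substitutions,
and (b) is Cauchy's inequality for $X^i$ on the circle $|X-1|=1/2$.

\smallskip
\emph{Step 1: the first family.}
Choose the columns $\ev'=(\ev_1',\ldots,\ev_m')$ of an isometric matrix with
$\ev_1=m^{\varepsilon/2}\ev_1'$, and replace the first family by $\Phi(1,w,\ev')$. By (a) and
(b), the value of the new form $(r,\nu)$ at $X^iY^\mu$ has absolute value at most
\begin{equation}\label{3.7}
\gamma^{n/m+r}\,c_\nu/c_\mu.
\end{equation}
This bound holds for all $r\ge0$, not only for $r<w\nu_1$.

\smallskip
\emph{Step 2: the second family.}
We define an auxiliary basis $\gv$. If $v\notin\Sigma$, let $\gv_j:=\pi_j\epsilon_j$, where
$\pi_j\in\overline{K_v}$ and $|\pi_j|=|z|^{t_j}$. If $v\in\Sigma$, put $\delta:=|z-1|$, choose
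$\pi\in\overline{K_v}$ with $|\pi|=(\gamma^2\delta)^w$, and let
$\gv:=(\pi^{-1}\ev_1',\ev_2',\ldots,\ev_m')$.

In both cases there is an isometric matrix $U$ such that the basis $\fv':=\gv U$ satisfies
$\xv=\beta\fv_1'$. Here $|\beta|$ is the maximum norm ($v$ finite) or the euclidean norm ($v$
infinite) of the vector of coordinates of $\xv$ with respect to $\gv$. We have
\begin{equation}\label{3.8}
|\beta|\le(2\sqrt m)^\varepsilon\|\xv\|_v.
\end{equation}
This is immediate unless $v\in\Sigma$ is infinite. In that case the first coordinate has
absolute value at most $(4\delta)^w\sqrt m\max_j|x_j|$, and the vector of the other coordinates
has length at most that of $\xv-x_1\ev_1$. So $|\beta|^2\le(16^w+1)m\|\xv\|_v^2$, which gives
\eqref{3.8}. Further, $\tau:=\det\fv'$ satisfies
\begin{equation}\label{3.9}
|\tau|=|z|^{t^*}\quad(v\notin\Sigma),\qquad|\tau|=(\gamma^2\delta)^{-w}\quad(v\in\Sigma).
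\end{equation}
We replace the second family by $\Phi(z,\theta,\fv')$. Let $\Delta'$ be the determinant obtained
by applying the two transformations to all the columns, including the extra ones. By Lemma
\ref{lem3.3},
\begin{equation}\label{3.10}
\log|\Delta|=\log|\Delta'|+\tfrac12\varepsilon w\,\Xi\log m+\theta\,\Xi\log|\beta/\tau|+o(\Xi).
\end{equation}

Suppose that $v\notin\Sigma$. By (a) and (b), the value of the form $(r,\nu)$ of the new second
family at $X^iY^\mu$ has absolute value at most
$\gamma^{n/m+r}|z|^{i+\tv\cdot\mu-r}c_\nu/c_\mu$. By \eqref{3.3}, this is at most
\begin{equation}\label{3.11}
\gamma^{n/m+r}\,|z|^{-r}\max(1,|z|)^{\eta n}\,c_\nu/c_\mu.
\end{equation}

Suppose that $v\in\Sigma$. By (a) we have
\[
P_{\fv',\nu}=\sum_{\nu'\in\NN}u_{\nu\nu'}\,\pi^{-\nu_1'}P_{\ev',\nu'},\qquad
|u_{\nu\nu'}|\le c_\nu/c_{\nu'},
\]
with $u_{\nu\nu'}$ independent of $P$. Taylor expansion at $1$ gives
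\[
\frac{P_{\ev',\nu'}^{(r)}(z)}{r!}
=\sum_{r'\ge r}\binom{r'}r(z-1)^{r'-r}\,\frac{P_{\ev',\nu'}^{(r')}(1)}{r'!}.
\]
The terms with $r'<w\nu_1'$ are multiples of forms of the new first family. We remove them by
row operations, which do not change $\Delta'$. For $P=X^iY^\mu$, the term with index $r'$ has
absolute value at most $\gamma^{n/m}\delta^{-r}(\gamma^2\delta)^{r'}c_{\nu'}/c_\mu$, by
\eqref{3.7}. We have $\gamma^2\delta<1$, and even $\gamma^2\delta\le1/2$ if $v$ is infinite. So
the sum of the remaining terms has absolute value at most
$2\gamma^{n/m}\delta^{-r}|\pi|^{\nu_1'}c_{\nu'}/c_\mu$. Hence, after the row operations, the
entry in the row $(r,\nu)$ of the second family and the column $X^iY^\mu$ has absolute value at
most
\begin{equation}\label{3.12}
2N\gamma^{n/m}\,\delta^{-r}\,c_\nu/c_\mu.
\end{equation}

\smallskip
\emph{Step 3: the determinant.}
We expand $\Delta'$ as a sum over permutations. The matrix has order $O(nN)$, and
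$\log N=O(\log n)$. So the number of permutations, and the factors $2N$ in \eqref{3.12},
contribute $O(nN\log n)=o(\Xi)$ to $\log|\Delta'|$.

All the row operations made above have coefficients at most $e^{O(n)}$, so the entries of the
extra columns are at most $e^{O(n)}$. The bounds \eqref{3.7}, \eqref{3.11} and \eqref{3.12} are
at least $e^{-O(n)}$. So they remain valid in the extra columns if $1/c_\mu$ is replaced by
$e^{O(n)}$. As there are at most $2N$ such columns, this costs $O(nN)=o(\Xi)$.

The factors $c_\nu$ from the rows and $1/c_\mu$ from the columns contribute
\[
\sum_{\nu\in\NN}\big(\lceil w\nu_1\rceil+\lceil\theta\nu_1\rceil\big)\log c_\nu
-\eta n\sum_{\mu\in\NN}\log c_\mu.
\]
Since $c_\nu$ is a symmetric function of $\nu_1,\ldots,\nu_m$, we have the identity
\[
\sum_{\nu\in\NN}\nu_1\log c_\nu=\frac nm\sum_{\nu\in\NN}\log c_\nu.
\]
As $\eta=(w+\theta)/m$, the main terms cancel, and this contribution is $O(nN)=o(\Xi)$ as well.

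The remaining factors are summed by means of \eqref{3.6}. We combine the result with
\eqref{3.8}--\eqref{3.10}. The first family contributes to $\limsup\Xi^{-1}\log|\Delta|$ at most
\[
\varepsilon w\big(\tfrac12\log m+(\sigma+w)\log2\big).
\]
The second family contributes at most $\theta$ times
\begin{multline*}
\log\|\xv\|_v-(t^*+\theta)\log|z|+\sigma(w+\theta)\log^+|z|\\
+\varepsilon\big(\log(2\sqrt m)+(\sigma+\theta)\log2\big)
\end{multline*}
if $v\notin\Sigma$, and at most $\theta$ times
\[
\log\|\xv\|_v-(w-\theta)\lambda_v+\varepsilon\big(\log(2\sqrt m)+(\sigma+2w)\log2\big)
\]
if $v\in\Sigma$. In the latter case $\log|z|\le\varepsilon\log(9/8)$, so the term
$-(t^*+\theta)\log|z|$ can be inserted at the cost of $\frac1{10}\varepsilon\log m$. Since
$m\ge2$, $\sigma\le3/2$, $w\le1/8$ and $\theta\le w/2$, the terms involving $\varepsilon$ add up
to at most
\[
\varepsilon\big(\tfrac{17}8w+\tfrac72\theta\big)\log m\le4\varepsilon w\log m
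=4\varepsilon\theta m\log m.
\]
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop3.1}]
Outside a finite set of places which does not depend on $n$, the numbers $z,z-1,x_1,\ldots,x_m$
are units. At these places $A_v=0$ and all the entries of our matrix are integral, so that
$|\Delta|_v\le1$. We apply the product formula to $\Delta$, use Lemma \ref{lem3.4} at the other
places, divide by $\theta\,\Xi$, and let $n\to\infty$. This gives $\sum_vd_vA_v\ge0$. By the
product formula for $z$ and \eqref{3.1}, it follows that
\[
0\le\log H(\xv)+\sigma(w+\theta)h(z)-(w-\theta)\big(h(z)-\log16\big)+4m\log m.
\]
Finally, $\sigma(w+\theta)-(w-\theta)=w(3/m+1/m^2)\le4w/m$, and $w\log16\le m\log m$.
\end{proof}

\section{Proof of Theorem \ref{thm2.6}}\label{sec4}

We keep the notation $d_v$, $\Sigma$, $\lambda_v$ of Section \ref{sec3}, identify prime ideals
with finite places, and write $h:=h(z)$. Each factor in the product defining $\Theta$ is at least
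$1$. So we may assume that $\ord_\fp z\neq0$ for all $\fp\in\PP$, and then
$\PP\cap\Sigma=\emptyset$. Put
\[
U:=10^5W,\qquad G:=8\sqrt{U\log U},\qquad m:=\Big\lceil\sqrt{U/\log U}\,\Big\rceil.
\]
Since $U\ge3\cdot10^5$, we have
\begin{equation}\label{4.1}
G\le U/16,\qquad4U/m+5m\log m<G-2.
\end{equation}
We may assume that $h\ge U$. Put
\[
w:=\frac1{\lceil h/U\rceil},\qquad T:=\big\lceil2m\cdot13^de^{d(G+1)}\Theta\big\rceil.
\]
Then $U/2\le wh\le U$. We shall prove that $4mMTw>1$. This implies
\[
h\le U/w<4mMTU\le12m^2U(13e)^de^{dG}M\Theta,
\]
which is a bound of the required shape.

Suppose on the contrary that $4mMTw\le1$. Then every element $t$ of
$\mathcal T:=\{0,2w,\ldots,2(T-1)w\}$ satisfies $t\le1/(2m)$ and $tM\le1$. Note that
\begin{equation}\label{4.2}
e^{-dM}\le|N_{K/\Qq}(z)|\prod_{\fp\in\PP}N\fp^{-\ord_\fp z}\le e^{dM}.
\end{equation}

We first introduce a modulus. Put
\[
\fq:=\prod_{\fp\in\Sigma}\fp^{\lfloor w\ord_\fp(z-1)\rfloor},\qquad
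Z:=N\fq\cdot\prod_{v\mid\infty}e^{dd_vw\lambda_v}.
\]
By \eqref{3.1} and \eqref{2.4}, the sum of the $d_v\lambda_v$ over the infinite places and the
places in $\QQ$ is at least $h/2-3\ge h/4$. Hence
\[
\log Z\ge\frac{dU}8-\sum_{\fp\in\QQ}\log N\fp.
\]
By \eqref{4.1} we have $U/8\ge G+W$, and so
\begin{equation}\label{4.3}
Z\ge e^{d(G+3)}\Theta\ge2e^{d(G+1)}\Theta.
\end{equation}

Next, we count elements of $K$ whose absolute values are roughly those of $z^t$. Given real
numbers $\beta_\fp\in[0,1)$ for $\fp\in\PP$, put $B:=e^{-G}\prod_{\fp\in\PP}N\fp^{\beta_\fp/d}$.
For $t\in\mathcal T$ define
\begin{gather*}
\fa_t:=\fq^{-1}\prod_{\fp\in\PP}\fp^{\lceil t\ord_\fp z+\beta_\fp\rceil},\\
\Lambda_t:=\big\{x\in\fa_t:\ |x|_v\le B|z|_v^te^{w\lambda_v}\mbox{ for all }v\mid\infty\big\}.
\end{gather*}
By the counting form of Minkowski's theorem, a compact symmetric convex body of volume $V$ in
$\Rr^d$ contains at least $V/(2^d\det\Lambda)$ points of a lattice $\Lambda$. Together with
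\eqref{4.2}, this gives
\[
\#\Lambda_t\ge\frac{B^d|N_{K/\Qq}(z)|^t\prod_{v\mid\infty}e^{dd_vw\lambda_v}}{|D_K|^{1/2}N\fa_t}
\ge\frac{Z}{|D_K|^{1/2}e^{d(G+1)}}\prod_{\fp\in\PP}N\fp^{-\phi_\fp(t)},
\]
where $\phi_\fp(t):=\lceil t\ord_\fp z+\beta_\fp\rceil-(t\ord_\fp z+\beta_\fp)$. If the
$\beta_\fp$ are independent and uniformly distributed in $[0,1)$, then so are the $\phi_\fp(t)$
for each fixed $t$, and the mean value of $N\fp^{-\phi_\fp(t)}$ is $(1-1/N\fp)/\log N\fp$.
Therefore we can choose the $\beta_\fp$ such that
\[
\sum_{t\in\mathcal T}\#\Lambda_t\ge\frac{TZ}{e^{d(G+1)}\Theta}.
\]
In view of \eqref{4.3} and the choice of $T$, there are at least $m\cdot13^dZ$ pairs $(t,x)$ with
$t\in\mathcal T$ and $x\in\Lambda_t\setminus\{0\}$.

We distribute these pairs over classes. For $\fp\in\Sigma$, we record the class of $x$ modulo the
local ring at $\fp$. Since $\PP\cap\Sigma=\emptyset$, this gives at most $N\fq$ possibilities in
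all. For an infinite place $v\in\Sigma$ we have $|x|_v\le2Be^{w\lambda_v}$. We divide $K_v$ into
intervals or squares of side $B/3$ and record which of these contains $x$. This gives at most
$(13e^{w\lambda_v})^{dd_v}$ possibilities. So there are at most $13^dZ$ classes, and one of them
contains $m$ pairs $(t_1,x_1),\ldots,(t_m,x_m)$. For these pairs,
\begin{equation}\label{4.4}
|x_i-x_j|_v\le
\begin{cases}
1&\mbox{if $v\in\Sigma$ is finite},\\
B/2&\mbox{if $v\in\Sigma$ is infinite}.
\end{cases}
\end{equation}

The numbers $t_j$ are distinct. Indeed, suppose that $t_i=t_j=t$ with $i\neq j$. Then
$y:=x_i-x_j$ is non-zero. By \eqref{4.4}, it lies in $\fa_t\fq$ and satisfies
$|y|_v\le2B|z|_v^t$ for all $v\mid\infty$. Hence
\[
\prod_{\fp\in\PP}N\fp^{t\ord_\fp z+\beta_\fp}\le|N_{K/\Qq}(y)|\le(2B)^d|N_{K/\Qq}(z)|^t.
\]
By \eqref{4.2} this implies $1\le2e^{1-G}$, which is false. So we may assume that
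$t_1<\cdots<t_m$, and then \eqref{3.2} holds.

We now estimate the twisted height of $\xv:=(x_1,\ldots,x_m)\in(K^*)^m$, using the definition of
$\Lambda_t$ and \eqref{4.4}.
\begin{itemize}
\item If $v\in\Sigma$ is finite, then $\|\xv\|_v\le1$.
\item If $v=\fp\in\PP$, then $\|\xv\|_v^{d_v}\le N\fp^{-\beta_\fp/d}$.
\item If $v$ is any other finite place, then $\log\|\xv\|_v\le t_m\big|\log|z|_v\big|$. Together
these places contribute at most $t_mM\le1$ to $\log H(\xv)$.
\item If $v$ is infinite, then $\|\xv\|_v\le2B$.
\end{itemize}
Adding up, we get $\log H(\xv)\le-G+1+\log2<-G+2$. On the other hand, Proposition \ref{prop3.1}
and \eqref{4.1} give
\[
\log H(\xv)\ge-4U/m-5m\log m>-G+2.
\]
This contradiction completes the proof. \qed

\section{Proofs of Theorems \ref{thm2.1} and \ref{thm2.4}}\label{sec5}

It suffices to prove Theorem \ref{thm2.4}. In this section, implied constants are effectively
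computable in terms of $F$. We may assume that the forms in $\LL_F$ have their coefficients in the
ring of integers of $K$. Let $\PP=\QQ$ be the set of prime ideals of $K$ above the primes in $S$.

We first estimate $\Theta$ and $W$. For $u>1$ put
\[
\psi(u):=\frac{\log u}{1-1/u}=\Big(\int_0^1u^{-y}\,dy\Big)^{-1}.
\]
Then $1\le\psi(u)\le u$, and $\psi(u^f)\le\psi(u)^f$ for $f\ge1$ by Jensen's inequality. Moreover,
$\prod_i(1-1/p_i)^{-1}\le s+1$. Hence
\[
\Theta\ll\prod_{i=1}^s\psi(p_i)^d\le(s+1)^d(\log p_1\cdots\log p_s)^d,\qquad
W\ll\log(p_1\cdots p_s).
\]
Consequently, for a suitable $c_4$ depending only on $F$,
\[
1\le\Theta\exp\big(c_0d\sqrt{W\log W}\,\big)\le
\Omega:=L(p_1\cdots p_s)^{c_4}(\log p_1\cdots\log p_s)^d.
\]

Let $\xv$ be admissible, and put $b:=|F(\xv)|/[F(\xv)]_S$. The numbers $\ell(\xv)$, for
$\ell\in\LL_F$, are non-zero algebraic integers, and a product of positive powers of them is a
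fixed multiple of $F(\xv)$. Therefore
\begin{equation}\label{5.1}
\sum_{\fp\notin\PP}\ord_\fp(\ell(\xv))\log N\fp\ll1+\log b\qquad(\ell\in\LL_F).
\end{equation}
Let $\ell,\ell'$ be adjacent, say $\alpha\ell+\alpha'\ell'+\alpha''\ell''=0$, and put
\[
z:=-\frac{\alpha'\ell'(\xv)}{\alpha\ell(\xv)},\qquad\mbox{so that}\quad
z-1=\frac{\alpha''\ell''(\xv)}{\alpha\ell(\xv)}.
\]
Then $z\neq0,1$. By \eqref{5.1}, both $M$ and the left-hand side of \eqref{2.4} are
$\ll1+\log b$. If \eqref{2.4} fails, then $h(z)\ll1+\log b$. If it holds, then we apply Theorem
\ref{thm2.6}. In either case,
\begin{equation}\label{5.2}
h\big(\ell'(\xv)/\ell(\xv)\big)\ll\Omega(1+\log b).
\end{equation}
By following paths in the graph, we obtain \eqref{5.2} whenever $\ell$ and $\ell'$ lie in the same
component. If $k>1$, then \eqref{2.1} shows that for each $\ell\in\LL_i$ the number
$x_q/\ell(\xv)$ is a fixed linear combination of the numbers $\ell'(\xv)/\ell(\xv)$ with
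$\ell'\in\LL_i$. So its height is $\ll\Omega(1+\log b)$. Since $x_q\neq0$, it follows that
\eqref{5.2} holds for all $\ell,\ell'\in\LL_F$.

As $\LL_F$ has rank $q$, the coordinates of $\xv/\ell(\xv)$ are fixed linear combinations of these
quotients. Since the coordinates of $\xv$ are coprime, the height of $\xv$ as a projective point is
$\log\|\xv\|$. Hence $\log\|\xv\|\ll\Omega(1+\log b)$, and so also
$\log|F(\xv)|\ll\Omega(1+\log b)$. For $c_3$ sufficiently large, both left-hand sides are at most
$\kappa^{-1}(1+\log b)$. The first estimate is \eqref{2.2}. The second gives
$b\ge e^{-1}|F(\xv)|^\kappa$, which implies \eqref{2.3}. \qed

\section{Lower bounds for greatest square-free factors}\label{sec6}

For Theorems \ref{thm2.2} and \ref{thm2.3} we need the following results of Pasten, obtained by
means of Shimura curves \cite{Pa1}; see also \cite{Pa2} and \cite[\S5.1]{Pa3}.

\begin{thmalpha}\label{C}
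\textup{(i)} For all coprime positive integers $a,b,c$ with $a+b=c$ one has
\[
\prod_{p\mid abc}\ord_p(abc)\ll Q(abc)^3.
\]
\textup{(ii)} Let $S_0$ be a finite set of primes. Let $E$ be an elliptic curve over $\Qq$, of
conductor $N_E$ and minimal discriminant $\Delta_E$, which is semistable outside $S_0$ and has at
least two primes of bad reduction outside $S_0$. Then
\[
\prod_{p\mid N_E,\ p\notin S_0}\ord_p(\Delta_E)\ll_{S_0}N_E^6.
\]
\end{thmalpha}

\begin{lem}\label{lem6.1}
Let $F\in\Zz[X,Y]$ be a cubic form of discriminant $D\neq0$, and let $x,y$ be coprime integers
with $a:=F(x,y)\neq0$. Then for every $B\ge2$, the number of primes $p$ with $\ord_pa>B$ is
\[
\ll_F1+\frac{\log Q(a)}{\log B}.
\]
\end{lem}

\begin{proof}
For $F=XY(X+Y)$ and $x,y>0$, which is the case needed for Theorem \ref{thm2.2}, this follows at once
from Theorem \ref{C}(i).

In general, after a substitution from $\mathrm{GL}_2(\Zz)$, which does not change $D$, we may assume
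that $(x,y)=(1,0)$. Then $F=aX^3+a_1X^2Y+a_2XY^2+a_3Y^3$. The elliptic curve
\[
E:\quad V^2=U^3+a_1U^2+aa_2U+a^2a_3
\]
has discriminant $16a^2D$. Let $S_0$ be the set of primes dividing $6D$. If $p\notin S_0$ divides
$a$, then $D\equiv a_1^2(a_2^2-4a_1a_3)\pmod p$, so $p\nmid a_1$. Hence the equation reduces modulo
$p$ to the nodal cubic $V^2=U^2(U+a_1)$. It is therefore minimal at $p$, the reduction is
multiplicative, and $\ord_p\Delta_E=2\ord_pa$. At all other primes outside $S_0$ the reduction is
good. Since the exponents in the conductor are at most $8$, we have $N_E\ll_DQ(a)$. If $a$ has at
most one prime divisor outside $S_0$, there is nothing to prove. Otherwise the lemma follows from
Theorem \ref{C}(ii).
\end{proof}

\begin{proof}[Proofs of Theorems \ref{thm2.2} and \ref{thm2.3}]
We may assume that $F$ itself is a cubic form of non-zero discriminant. As in \cite{Pa2}, we
separate the primes according to the size of their exponents. Put $a:=F(x,y)$,
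$R:=\max(16,Q(a))$ and $B:=L(R)$. Let $S$ consist of $2$ and the primes $p$ with $\ord_pa>B$. By
Lemma \ref{lem6.1},
\[
s\ll_F\sqrt{\log R/\log_2R}.
\]
Hence $\log p_1\cdots\log p_s\le(\log R)^s\le L(R)^{O_F(1)}$. Further,
\[
p_1\cdots p_s\le2R,\qquad\log\big(|a|/[a]_S\big)\le B\log R.
\]
Inserting these estimates into \eqref{2.2}, we obtain
\begin{equation}\label{6.1}
\log\max(|x|,|y|)\le L(R)^{O_F(1)}.
\end{equation}
For $F=XY(X+Y)$ this gives Theorem \ref{thm2.2}. In general, \eqref{6.1} says that
$(\log_2H)^2\ll_F\log R\cdot\log_2R$ for large $H$. Now either $\log R\ge(\log_2H)^2$, or else
$\log_2R\le2\log_3H$. In both cases Theorem \ref{thm2.3} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2.5}]
Let $S$ be the set of primes dividing $F_0$, and put $X:=\log Q(F_0)$ and $A:=\log_2|F_0|$. By
\eqref{2.3} we have $\log|F_0|\le\kappa^{-1}\log3$. In particular, $X\to\infty$ effectively as
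$|F_0|\to\infty$. By the inequality between the arithmetic and geometric means,
\[
A\le d\,s\log(X/s)+O_F\big(\sqrt{X\log X}\,\big).
\]
Since $s!\le Q(F_0)$, we have $s\le(1+o(1))X/\log X$. The function $s\log(X/s)$ is increasing for
$s\le X/e$, and so
\[
A\le(d+o(1))\frac{X\log_2X}{\log X}.
\]
If $X\ge A^2$ we are done. Otherwise $A\le X\le A^2$ for large $A$, and we obtain
$X\ge(1/d-o(1))A\log A/\log_2A$. All the error terms are effective.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2.7}]
Apply Theorem \ref{thm2.6} with $K=\Qq$ and $z=(a/b)^n$, taking for $\PP$ the set of primes dividing
$ab$ and for $\QQ$ the set of primes dividing $a^n-b^n$. Then \eqref{2.4} holds, $M=1$, and
$W=\log Q(a^n-b^n)+O_{a,b}(1)$. So $(\log n)^2\ll_{a,b}W\log W$, and the corollary follows.
\end{proof}

\section{Additional comments}\label{sec7}

The bundle $\EE$ in Lemma \ref{lem3.2} comes from a parabolic bundle on the projective line, in the
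sense of Mehta and Seshadri \cite{MS}. Proposition \ref{prop3.1} was suggested by the inequality of
Bogomolov--Gieseker type on arithmetic surfaces, for which we refer to Moriwaki \cite{Mo} and
Soul\'e \cite{So}. That inequality is not used in the proof. Its dependence on the rank is mild, and
in our argument this is reflected in the cancellation of the multinomial coefficients in Step 3 of
Lemma \ref{lem3.4}.

The factor $L(p_1\cdots p_s)^{c_1}$ in Theorem \ref{thm2.1} is not smaller than the factor $c^sP^d$
in Theorem \ref{A} for every $S$. When $s$ and $\log P$ have the same order of magnitude, it can be
as large as $\exp(O_F(s\sqrt{\log s}))$. In that range Theorem \ref{A} may be the better of the two.

Theorem \ref{C} is used only for Theorems \ref{thm2.2} and \ref{thm2.3}, and we make no claim about
the effectivity of the constants in these two theorems. All our other results are effective. We do
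not know how to extend Theorem \ref{thm2.3} to all binary forms with three non-proportional linear
factors. By the argument of Section \ref{sec6}, it would suffice to prove Lemma \ref{lem6.1} for
such forms. Finally, Theorem \ref{thm2.2} remains far from the $abc$ conjecture, which predicts that
$\log_2c\le\log_2R+O(1)$.

\begin{thebibliography}{99}

\bibitem{Bo}
E. Bombieri, \emph{Effective Diophantine approximation on $\mathbb G_m$},
Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{20}, 61--89 (1993).

\bibitem{BEG}
Y. Bugeaud, J.-H. Evertse and K. Gy\H{o}ry,
\emph{$S$-parts of values of univariate polynomials, binary forms and decomposable forms at integral points},
Acta Arith. \textbf{184}, 151--185 (2018).

\bibitem{FW}
G. Faltings and G. W\"ustholz, \emph{Diophantine approximations on projective spaces},
Invent. Math. \textbf{116}, 109--138 (1994).

\bibitem{GV}
S. Gross and A. Vincent, \emph{On the factorization of $f(n)$ for $f(x)$ in $\Zz[x]$},
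Int. J. Number Theory \textbf{9}, 1225--1236 (2013).

\bibitem{GY}
K. Gy\H{o}ry and K. Yu,
\emph{Bounds for the solutions of $S$-unit equations and decomposable form equations},
Acta Arith. \textbf{123}, 9--41 (2006).

\bibitem{La}
M. Laurent, \emph{Linear forms in two logarithms and interpolation determinants},
Acta Arith. \textbf{66}, 181--199 (1994).

\bibitem{Laz}
R. Lazarsfeld, \emph{Positivity in Algebraic Geometry II}, Springer (2004).

\bibitem{MS}
V. B. Mehta and C. S. Seshadri,
\emph{Moduli of vector bundles on curves with parabolic structures},
Math. Ann. \textbf{248}, 205--239 (1980).

\bibitem{Mo}
A. Moriwaki, \emph{Inequality of Bogomolov--Gieseker type on arithmetic surfaces},
Duke Math. J. \textbf{74}, 713--761 (1994).

\bibitem{Pa1}
H. Pasten, \emph{Shimura curves and the $abc$ conjecture},
J. Number Theory \textbf{254}, 214--335 (2024).

\bibitem{Pa2}
H. Pasten, \emph{The largest prime factor of $n^2+1$ and improvements on subexponential $ABC$},
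Invent. Math. \textbf{236}, 373--385 (2024).

\bibitem{Pa3}
H. Pasten, \emph{A bound related to the $abc$ conjecture}, arXiv:2612.02284 (2026).

\bibitem{So}
C. Soul\'e, \emph{A vanishing theorem on arithmetic surfaces},
Invent. Math. \textbf{116}, 577--599 (1994).

\bibitem{ST}
C. L. Stewart and R. Tijdeman, \emph{On the Oesterl\'e--Masser conjecture},
Monatsh. Math. \textbf{102}, 251--257 (1986).

\bibitem{SY}
C. L. Stewart and K. Yu, \emph{On the $abc$ conjecture, II},
Duke Math. J. \textbf{108}, 169--181 (2001).

\bibitem{Zh}
R. Zhang, \emph{A subexponential upper bound for $\log c$ in the $abc$ conjecture},
preprint (2026), as cited in \cite{Pa3}.

\end{thebibliography}
\end{document}
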